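\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title{Secant dimensions of three-way tensors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 14N07; Secondary: 15A69, 14H60, 62R01}
\keywords{Algebraic statistics, naive Bayes model, Segre variety, secant variety, generic rank, elliptic curve}

\begin{abstract}
The naive Bayes model for three discrete random variables is a secant variety of a product of three projective spaces. We prove the conjecture of Abo, Ottaviani and Peterson on the dimensions of these varieties for all but finitely many formats $a\times b\times c$. Friedland's formula for the generic rank follows for the same formats. There is no restriction on the ratios of the sides. In particular, Strassen's family is the only infinite family of balanced defective three-way formats.
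\end{abstract}

\maketitle

\section{Introduction}

The dimension of a statistical model with a hidden variable can be smaller than its number of parameters. Sturmfels and Zwiernik \cite[\S 6]{SZ} meet this phenomenon for context-specific independence models, and they find the dimensions one model at a time from ranks of Jacobians. All of their models sit inside {\em naive Bayes models}, that is, secant varieties of Segre varieties. For binary variables the dimensions of the latter are known \cite{CGG2}. For arbitrary state spaces the question is open, and its oldest case is that of three variables. This case is our subject.

Let $A,B,C$ be complex vector spaces of dimensions $a\le b\le c$, and let $\sigma_s\subseteq A\otimes B\otimes C$ be the closure of the set of tensors of rank at most $s$. Its {\em expected dimension} is
\begin{equation}\label{eq:exp}
\min\{\,s(a+b+c-2),\ abc\,\}.
\end{equation}
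The true dimension is known for matrix pencils ($a=2$) and for {\em unbalanced} formats, where $c>ab-a-b+3$; see \cite{AOP,CGG1}. For the other formats, Abo, Ottaviani and Peterson \cite{AOP} proposed that (\ref{eq:exp}) is correct with two exceptions. These are the format $3\times4\times4$ and Strassen's family $3\times b\times b$ with $b$ odd \cite{Str}. Friedland \cite{Fri} conjectured the resulting formula for the generic rank. Our main result is as follows.

\begin{thm}\label{thm:main}
There is a constant $b_0$ with the following property. Let
$$3\le a\le b\le c\le ab-a-b+3\qquad\hbox{and}\qquad b\ge b_0 .$$
Then $\sigma_s$ has the expected dimension for every $s$, unless $a=3$, $b=c$ is odd and $s=(3b-1)/2$.
\end{thm}

In the excluded case $\sigma_s$ fails to fill the ambient space \cite{Str}. Only finitely many balanced formats have $b<b_0$. We do not settle these, and we have not computed a value for $b_0$.

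Strassen \cite{Str} treated families of formats that satisfy divisibility conditions, and Lickteig \cite{Lic} treated $a=b=c$. Further families come from the induction in \cite{AOP}, and small formats have been checked by computer \cite{Fri,VVM}. Blomenhofer and Casarotti \cite{BC} proved (\ref{eq:exp}) whenever $s$ differs from $abc/(a+b+c-2)$ by at least $a+b+c-2$. The difficulty lies in the values of $s$ closest to that quotient, where a degeneration cannot afford to waste a single dimension.

We use several known ideas. Splitting a factor is the method of \cite{AOP,Str}. Counting homomorphisms according to their images follows Schofield \cite{Sch}. Collisions of double points were used for such problems in \cite{CM,GO}, and the varieties in Lemma \ref{lem:pattern} are varieties of orthogonal representations in the sense of \cite{LSS}. The main new step is to restrict the smallest factor to an elliptic curve. Most of the tangency conditions then become sections of a semistable vector bundle, and the rest can be handled by a count of parameters.

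The plan is as follows. Section 2 turns the problem into a maximal rank statement. Sections 3 and 4 prove it for fixed $a$ and large $b$. For large $a$, Section 5 treats the formats near the unbalanced range and Section 6 treats all others. Section 7 completes the proof and derives consequences for generic rank and identifiability.

\section{Forms and relations}

Put $m=a+b-2$. By Terracini's lemma, $\dim\sigma_s$ is the dimension of the sum of the tangent spaces to $\sigma_1$ at $s$ general points $x_i\otimes y_i\otimes z_i$. It suffices to consider the values of $s$ obtained by rounding $abc/(m+c)$ down and up, together with $s=(3b+1)/2$ in Strassen's family. That last value is treated in Example \ref{ex:strassen}. Let $Q$ be the span of the matrices $w_i=x_i\otimes y_i$, and put
$$W=(A\otimes B)/Q,\qquad T_i=(x_i\otimes B+A\otimes y_i)/\langle w_i\rangle .$$
These spaces have dimensions $t=ab-s$ and $m$. The sum of the tangent spaces contains $Q\otimes C$. Hence our task is to show that the map
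$$\Phi:\ T_1\oplus\cdots\oplus T_s\to W\otimes C,\qquad (u_i)\mapsto\textstyle\sum u_i\otimes z_i$$
has maximal rank.

We may assume $c\le ab-m$. Indeed, for $c=ab-m+1$ the two values of $s$ are $c-1$ and $c$. Injectivity for $s=c-1$ is inherited from the format $a\times b\times(c-1)$. Surjectivity for $s=c$ holds because a general $c$-dimensional space of matrices is then spanned by matrices of rank one. We set
$$\rho=t-m,\qquad \eps=ct-sm,\qquad \delta=a-2 .$$
Our assumptions imply $s\ge c$, $\rho\ge0$ and $|\eps|<m+c$.

A {\em relation} is an element of $\ker\Phi$. Let $N_i\subseteq W^*$ be the annihilator of $T_i$. A {\em form} is a linear map $F:C\to W^*$ with $F(z_i)\in N_i$ for all $i$. The space $S$ of forms is dual to the cokernel of $\Phi$. We write $h^0=\dim S$ and $h^1=\dim\ker\Phi$, so that $h^0-h^1=\eps$. Maximal rank fails precisely when $h^0>\max(\eps,0)$.

\begin{lem}\label{lem:basic}
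Let the $w_i$ be general points of an irreducible variety of rank one matrices that spans $A\otimes B$, and let the $z_i$ be general.

{\rm (a)} If $(u_i)$ is a relation and $F$ is a form, then each $u_i$ annihilates $F(C)$.

{\rm (b)} Suppose $h^0>0$, and let $\Lambda=F(C)$ for a general form $F$. Let $\lambda=\dim\Lambda$, and let $\varrho$ be the rank of $\Lambda\to T_i^*$. Let $\cL$ be the family swept out by $\Lambda$ as $F$ and the $z_i$ vary. Then $\nu:=\lambda-\varrho\ge1$, and
\begin{equation}\label{eq:count}
\dim\cL+\lambda c\ \ge\ s\varrho+h^0 .
\end{equation}
\end{lem}

\begin{proof}
The rank of $\Phi$ is locally constant, so a relation extends along any path $z_i+\tau z$. Differentiating and applying $F$ gives (a). In (b), the number $\varrho$ is independent of $i$ by symmetry. Some $F(z_i)$ is nonzero, so $\nu=\dim(\Lambda\cap N_i)\ge1$. The tuples $(z_1,\ldots,z_s,F)$ form a variety of dimension $sc+h^0$. The map $F$ depends on at most $\dim\cL+\lambda c$ parameters, and it confines each $z_i$ to a subspace of codimension $\varrho$.
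\end{proof}

One family of formats needs a direct argument, in the manner of \cite{Str}.

\begin{lem}\label{lem:perfect}
If $c=m$ and $s=ab/2$ then $\Phi$ is bijective.
\end{lem}

\begin{proof}
We will not use $a\le b$, so we may assume that $a$ is even. Split $A$ into planes $A'$ and put $b$ of the $x_i$ in each. The slab $A'\otimes B\otimes C$ receives $b$ tangent spaces and $b(a-2)/2$ pencils $A'\otimes y\otimes z$. The tangent spaces span $A'\otimes B\otimes C'+\sum x_i\otimes y_i\otimes C$, where $C'$ is the span of their $z_i$. The quotient can be identified with $B\otimes C/C'$. There a pencil becomes $\langle y,\Delta y\rangle\otimes z$, where $\Delta$ is a fixed diagonal matrix with distinct eigenvalues.

Split $C/C'$ into planes and give $b$ pencils to each. Put $\lfloor b/2\rfloor$ of these in each of the two copies of $B$. They are independent, as the choice $y,\Delta^2y,\Delta^4y,\ldots$ shows. If $b$ is odd, one linear form on each copy of $B$ survives. These two forms are general, since diagonal matrices commute with $\Delta$. So the last pencil removes both.
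\end{proof}

\section{Bundles on an elliptic curve}

In this section and the next, $a$ is fixed, $b$ is large, and implied constants may depend on $a$. Note that $c,s,t=O(b)$ and $t\le s+O(1)$. Let $D\subset\PP(A)$ be an elliptic normal curve, so $A^*=H^0(L)$ for a line bundle $L$ of degree $a$. We specialize the $x_i$ to general points of $D$.

We need the following facts about vector bundles on $D$ \cite{Ati}. Every bundle is a sum of semistable bundles, and it deforms to a sum of pairwise non-isomorphic stable bundles of equal slope. Tensor products of semistable bundles are semistable. A semistable bundle has $H^1=0$ in positive degree and $H^0=0$ in negative degree. An indecomposable bundle of degree zero has $h^0\le1$. Finally, spherical twists are autoequivalences \cite{ST}, so they send semistable sheaves to shifts of semistable sheaves. This gives the following statement and its dual.
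\begin{itemize}
\item[(T)] Let $M$ be a line bundle and $V$ a semistable bundle of larger slope. The map $\Hom(M,V)\otimes M\to V$ is either injective with semistable cokernel or surjective with semistable kernel.
\end{itemize}

Let $\cB\supset B\otimes\cO$ be the bundle obtained by allowing a simple pole at each $x_i$ in the direction $y_i$. Define $\cC\supset C\otimes\cO$ in the same way from the $z_i$. Both have degree $s$. Let $\iota:C\to H^0(\cC)$ be the inclusion. The bundle $E=\cB^*\otimes L$ has rank $b$ and degree $t$, and $H^0(E)=W^*$. The vector $y_i$ defines a map $\beta_i:\cO(x_i)\to\cB$, which we also regard as a map $E(-x_i)\to L(-2x_i)$. There is an exact sequence
$$0\to E_{x_i}^*\to T_i\to H^0(L(-2x_i))^*\to0,$$
whose outer terms have dimensions $b$ and $\delta$. The space $N_i$ is the kernel of $\beta_i$ on $H^0(E(-x_i))$. In particular every form extends to a map of bundles:
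$$S\ \subseteq\ H:=\Hom(\cC,E).$$
For $\Lambda\subseteq H^0(E)$ we write $\Lambda(-x)=\Lambda\cap H^0(E(-x))$.

\begin{lem}\label{lem:free}
Consider a general configuration with $x_i\in D$.

{\rm (a)} Each of $\cB$ and $\cC$ is a sum of pairwise non-isomorphic stable bundles of equal slope. The subsheaves of $E$ of rank $e$ and degree $d\ge0$ form a family of dimension at most $et-bd$.

{\rm (b)} Keep the abstract bundles $\cB$ and $\cC$ fixed. Perturb $\iota$ arbitrarily, and let the $x_i$ follow the zeros of $\det\iota$. Then perturb $\beta_i\in H^0(\cB(-x_i))$ arbitrarily for $i=1,\ldots,b-1$. The result comes from a nearby configuration.
\end{lem}

\begin{proof}
(a) The subsheaf $\cB^*\subset B^*\otimes\cO$ is a general point of a Quot scheme. The cokernel of the Kodaira--Spencer map is a sum of copies of $H^1(\cB)$. This vanishes because the $y_i$ span $B$. So the family is versal, and likewise for $\cC$. This gives the first claim. By generic smoothness, a general subsheaf $I$ in any component extends along all first order deformations of $E$. Thus the surjection $\Ext^1(E,E)\to\Ext^1(I,E/I)$ is zero, and $\dim\Hom(I,E/I)=et-bd$.

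(b) The new $z_i$ are the kernels of $\iota$ at the $x_i$, and the class of $\sum x_i$ does not change. The $\beta_i$ embed $\cG=\bigoplus_{i<b}\cO(x_i)$ as a subbundle of $\cB$, since they did so initially. The quotient is $\cO(x_b+\cdots+x_s)$. Its canonical section lifts to $\cB$ because $H^1(\cG)=0$. We obtain $b$ sections of $\cB$ whose determinant has divisor $\sum x_i$, and their kernels are the new $y_i$.
\end{proof}

\begin{exmp}\label{ex:strassen}
The semistable bundle $\cC^*\otimes E$ has degree $\chi=ct-sb=s\delta+\eps$. If $\chi<0$ then $H=0$ and $\Phi$ is surjective. This covers $a=3$, $b=c$, $s=(3b+1)/2$. We also have $H=0$ when $\chi=0$, because translating all $x_i$ amounts to twisting by a general line bundle of degree zero.

Now let $a=3$, $b=c$ and $s=(3b-1)/2$. Then $3/2$ lies between the slopes of $\cC$ and $E$. Consider maps $\cC\to V\to E$, where $V$ is stable of rank two with determinant $L$. Every composition $\cO(x)\to V\to L(-x)$ vanishes, so all such maps are forms. This is how Strassen's exception appears on $D$. \qed
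\end{exmp}

\begin{lem}\label{lem:beta}
Let $x\in D$, $E'=E(-x)$ and $L'=L(-2x)$.

{\rm (a)} If $t<3b/2$, then every linear map $H^0(E')\to H^0(L')$ is induced by some $\beta\in\Hom(E',L')$.

{\rm (b)} If $(a-1)s>(2a-3)b$, then no nonzero section of $E'$ is killed by all $\beta$.

{\rm (c)} Let $0\ne\alpha\in H^0(L')^*$ and $K_\alpha=\{f\in H^0(E'):\alpha(\beta f)=0\hbox{ for all }\beta\}$. Then either $K_\alpha\subseteq H^0(E'(-p))$ for some $p\in D$, or $\dim K_\alpha\le k$. Here $k=0$ if $s>t$, and $k=t-s+2=O(1)$ otherwise.
\end{lem}

\begin{proof}
(a) By (T), the map $H^0(E')\otimes\cO\to E'$ is injective. Its cokernel is semistable of slope $(t-b)/(2b-t)<1\le\deg L'$, so there is no obstruction to extending a map to $L'$.

(b) By the dual of (T), the kernel of $E'\to\Hom(E',L')^*\otimes L'$ is zero or semistable of degree $t-b-\delta(s-b)=(2a-3)b-(a-1)s<0$.

(c) By Serre duality, $\alpha$ is a nonsplit extension $0\to\cO\to V\to L'\to0$, and $K_\alpha$ consists of the maps $\cO\to E'$ that extend to $V$. If $V$ is semistable then $\dim\Hom(V,E')\le k$, since $V^*\otimes E'$ has degree $t-s$. Otherwise $V=M_1\oplus M_2$ with $\deg M_2\ge(\delta+1)/2$. This exceeds the slope $\delta/2+(t-s)/2b$ of $E'$. So each $f\in K_\alpha$ factors through the section $\cO\to M_1$, which has a zero because $\alpha$ does not split.
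\end{proof}

Part (a) shows that $\dim N_i=\rho$ when $t<3b/2$. For $\rho=1$ we need slightly more freedom than Lemma \ref{lem:free}(b) provides.

\begin{lem}\label{lem:one}
If $\rho=1$ then the lines $N_1,\ldots,N_t$ span $W^*$.
\end{lem}

\begin{proof}
Here $t=b+a-1$, and it suffices to construct one example. Let $\cG_1,\ldots,\cG_a$ be stable bundles of rank two and degree three, each obtained from $\cO^2$ by allowing poles at three general points, in the directions $e_1$, $e_2$, $e_1+e_2$. Call these points $x_1,\ldots,x_{3a}$. Each $\cG_j$ injects into a sum of two line bundles of degree two. Add a semistable summand to these $2a$ line bundles to reach rank $b$ and degree $s$. All slopes exceed $3/2$, so the injection of $\bigoplus\cG_j$ survives when this sum is deformed to a semistable bundle $\cB$. Put $E=\cB^*\otimes L$.

Take a general injection, and let $\beta_i$ be its restriction to $\cO(x_i)\subset\cG_j$. By (T), the map $H^0(E(-x_i))\otimes\cO(x_i)\to E$ is injective, with semistable cokernel of slope $1+o(1)$. So any map from its source to $\cG_j^*\otimes L$, which has slope $a-3/2$, extends to $E$. Moreover $H^0(\cG_j^*\otimes L(-x_i))$ maps onto $H^0(L(-2x_i))$, because the kernel sheaf is $L$ twisted down by three general points. Hence $\beta_i$ maps $H^0(E(-x_i))$ onto $H^0(L(-2x_i))$. Let $f_i$ span its kernel. If $f_1,\ldots,f_{3a}$ were dependent, the image of $\bigoplus\cO(x_i)\to E$ would have rank below $3a$ and slope above $1$. Its slope would then be at least $1+1/3a>t/b$, which is impossible.

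Now add general points $x_i$ and general $\beta_i\in H^0(\cB(-x_i))$ for $3a<i\le t$. By Lemma \ref{lem:beta}(a), the kernel vector $f_i$ is general in $H^0(E(-x_i))$. For a semistable bundle of slope above $1$, the sections that have a zero span all sections, since a linear form killing them would give a section of the dual bundle. Hence $f_1,\ldots,f_t$ are independent, and the bundle $\cG=\bigoplus\cG_j\oplus\bigoplus_{i>3a}\cO(x_i)$ of rank $b-1$ injects into $\cB$. One more general section exhibits $\cB^*$ as a subsheaf of $\cG^*\oplus\cO$ of colength $s-t$. Deform it so that the quotient is supported at distinct new points. This gives a configuration with independent lines $N_1,\ldots,N_t$.
\end{proof}

\section{Formats with a short side}

\begin{thm}\label{thm:short}
For fixed $a\ge3$ and all large $b$, the map $\Phi$ has maximal rank, apart from the exception in Theorem \ref{thm:main}.
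\end{thm}

We assume that maximal rank fails, and we distinguish two ranges of $t$.

\begin{proof}[Proof for $t\le 6b/5$]
Here $s>t$ and $c-t\ge b/4$. Take $\Lambda$ as in Lemma \ref{lem:basic}(b). Let $I\subseteq E$ be the subbundle that it generates generically, of rank $e=\theta b$ and degree $d\le\theta t$. Since $d<s$, the space $\Lambda$ generates $I$ at some $x_i$, and hence at all $x_i$ by symmetry. A nonzero map $I\to\cO$ would give a nonzero linear form on $C$ vanishing on all $z_i$. So $H^1(I)=0$ and $h^0(I)=d$.

We have $\varrho=e+r$, where $r$ is the rank of $\beta_i$ on $\Lambda(-x_i)$, a space of dimension $r+\nu$. By Lemma \ref{lem:beta}(a), this rank imposes $\nu(\delta-r)$ conditions on $\beta_i$. Counting the tuples $(\beta_1,\ldots,\beta_{b-1},\Lambda)$ with Lemma \ref{lem:free} gives
$$\dim\cL\ \le\ (et-bd)+\lambda(d-\lambda)-(b-1)\nu(\delta-r).$$
Insert this in (\ref{eq:count}), use $h^0>\theta\eps$, and put $\zeta=\theta\delta-r$. We obtain
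$$s\zeta\ >\ (b-1)\nu(\delta-r)+(c-\lambda)(d-\lambda)+(c-b)(\theta t-d).$$
The nonnegative numbers $d-\lambda$ and $\theta t-d$ add up to $\zeta+\theta\rho-\nu$. Therefore
\begin{equation}\label{eq:zeta}
s\zeta\ >\ (b-1)\nu(\delta-r)+(c-t)(\zeta+\theta\rho-\nu).
\end{equation}
Thus $\zeta>0$, which gives $r<\delta$ and then $\zeta\ge1/a$. The right side of (\ref{eq:zeta}) is at least $b\theta\rho/4$ and the left side is at most $ab\theta\delta$. So $\rho\le4a\delta$. It follows that $s=(\delta+1)b+O(1)$ and $c-t=\delta b+O(1)$. Dividing (\ref{eq:zeta}) by $b$ yields
$$\zeta+r\nu+o(1)\ \ge\ \delta\theta\rho\ =\ \rho(\zeta+r).$$
Since $1\le\nu\le\dim N_i=\rho$, this forces $\nu=\rho=1$. Now $\Lambda=W^*$ by Lemma \ref{lem:one}. Then $r=\delta$, a contradiction.
\end{proof}

\begin{proof}[Proof for $t>6b/5$]
By Example \ref{ex:strassen} we have $\chi>0$. Then $\dim H=\chi=O(b)$, the slopes satisfy $t/b-s/c=O(1/b)$, and $s\ge1.1c$. Since $H^1(\cC^*\otimes E)=0$, no nonzero relation lies in $\bigoplus E^*_{x_i}$. So, by symmetry, for each $i$ some relation has $u_i\notin E^*_{x_i}$. Lemma \ref{lem:basic}(a) now shows:
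\begin{equation}\label{eq:notonto}
\hbox{if $\Lambda$ is a sum of images of forms, then } \beta_i(\Lambda(-x_i))\ne H^0(L(-2x_i)).
\end{equation}
By the rank $e$ of $F\in H$ we mean its generic rank as a map of bundles. Its image $I$ has degree $d$ between $es/c$ and $et/b$. So the torsion of $E/I$ has length $O(1)$.

{\em Step 1: forms of small rank.} By Lemma \ref{lem:free}(a) we have $\dim\Hom(I,\cC)\le e$, and so $\dim\Hom(\cC,I)\le cd-es+e$. Hence the maps of rank $e$ form a family of dimension at most $e\chi/b+e=O(e)$. Fix $\eta>0$ such that the maps of rank at most $\eta b$ depend on fewer than $b/20$ parameters, and call them {\em small}. We claim that a general subspace of $S$ of dimension $\min(2,h^0)$ contains no nonzero small form.

Suppose first that $(a-1)s>(2a-3)b$. A nonzero form has $F(z_i)\ne0$ for more than $s-c\ge b/10$ indices. By symmetry we may take these to include all $i\le b/10$. For fixed $F$, each such index imposes a nontrivial condition on $\beta_i$, by Lemma \ref{lem:beta}(b). So Lemma \ref{lem:free}(b) shows that no nonzero form is small.

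Otherwise $a=3$ and $t\ge s$. The pair $(c,t-s)$ is not $(b,0)$, where $\chi=0$. It is not $(b,1)$, which is the exception, and it is not $(m,0)$, by Lemma \ref{lem:perfect}. In all other cases $h^0\ge\eps=c(t-s)+s(c-m)\ge b/2$, and the claim follows.

{\em Step 2: an inequality.} Let $S'\subseteq S$ have dimension $h\in\{1,2\}$, and suppose that its nonzero members have rank at least $e$. Let $\Lambda$ be the sum of their images, and let $\varrho$ be the largest rank of a map $\Lambda\to T_i^*$. Let $\ell$ be the smallest rank of $\Lambda\to E|_P$, where $P$ runs over effective divisors of degree two. With $\mu=\min(2,s/c)$ we claim that
\begin{equation}\label{eq:two}
h\chi\ \ge\ (b-1)(\ell-\varrho-k)_+\ +\ (c-\ell/h)\bigl(\mu e-\ell-O(1)\bigr)_+\ -\ 2 .
\end{equation}
The perturbations in Lemma \ref{lem:free}(b) do not change $H$, and $S'\subseteq H$ depends on at most $h\chi$ parameters. So it suffices to fix $S'$ and to count conditions on $\iota$ and $\beta_1,\ldots,\beta_{b-1}$.

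For $0\ne F\in S'$, the map $F_P:H^0(\cC)\to E|_P$ has rank at least $\mu e-O(1)$. If $s>2c$, this holds because $H^0(\cC)$ maps onto $\cC|_P$ and $E/I$ has bounded torsion. If $s\le2c$, it holds because $h^0(\ker F)\le(c-e)s/c$ and $h^0(E(-P))=O(1)$. Choose the images $\gamma_1,\ldots,\gamma_c$ under $\iota$ of a basis of $C$ one at a time. Let $U_j$ be the span of all $F_P(\gamma_i)$ with $F\in S'$ and $i\le j$. If $\dim U_c\le\ell$, then at least $c-\ell/h$ steps raise the dimension by less than $h$. At such a step $F_P(\gamma_j)\in U_{j-1}$ for some $F\ne0$, a condition of codimension at least $\mu e-\ell-O(1)$. The choice of $P$ accounts for the last term in (\ref{eq:two}).

Now fix $\iota$ as well. Let $e_i$ be the rank of $\Lambda\to E_{x_i}$ and $r_i$ the rank of $\beta_i$ on $\Lambda(-x_i)$. Then $e_i+r_i\le\varrho$, and $r_i<\delta$ by (\ref{eq:notonto}). So $\beta_i(\Lambda(-x_i))$ is killed by some $\alpha$ in a fixed projective space of dimension $r_i$. For each $\alpha$, this imposes at least $\ell-e_i-k$ linear conditions on $\beta_i$, by Lemma \ref{lem:beta}(c). This proves (\ref{eq:two}).

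{\em Step 3: there is only one form.} Apply (\ref{eq:two}) with $h=1$ to any form of rank $e>\eta b$. Since $\varrho\le e+\delta$, the first term gives $\ell\le e+O(1)$. The second term then gives $c-\ell=O(1)$. Hence $c=b+O(1)$, and every form that is not small has rank $b-O(1)$. If $h^0\ge2$, apply (\ref{eq:two}) to a general pencil of forms. The first term gives $\ell\le b+O(1)$. The second term is then of order $b^2$, which is impossible. So $h^0=1$ and $\eps=1-h^1\le0$. In particular, the theorem is proved whenever $\eps>0$.

{\em Step 4: the last form.} If $\eps<0$, then by Step 3 there is no relation among $s-1$ of the points. If $\eps=0$, the unique relation involves all points by symmetry. In both cases the space of relations embeds in each $T_i$. So Lemma \ref{lem:basic}(a) gives $\varrho\le m-h^1$ for the unique form. On the other hand $\varrho\ge e_i\ge b-O(1)$, and thus $\eps=O(1)$. With $j=c-b$ we have the identity
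$$4\eps\ =\ (m+c)\bigl(a(2b+j-\delta)-4s\bigr)+a(\delta^2-j^2).$$
As $\eps$ and $j$ are bounded, the first summand vanishes. Hence $j\ge\delta$, and Lemma \ref{lem:perfect} excludes $j=\delta$. Therefore $s>t$ and $k=0$, and
$$c-\varrho\ \ge\ 1+h^1\ \ge\ 2+a(2\delta+1)/4 .$$
Dividing (\ref{eq:two}) by $b$ gives $a\delta/2+o(1)\ge\min(1,a/2-1)\,(c-\varrho)$. These two inequalities are incompatible, both for $a=3$ and for $a\ge4$.
\end{proof}

\section{Nearly unbalanced formats}

From now on the $x_i$ are again general in $A$. When $t/m$ is bounded and $a$ is large, the space $Q$ has so many parameters that it can imitate a general subspace. We fix bases of $A$ and $B$, and we call the basis vectors $e_i\otimes e_j$ {\em cells}. Let $\Omega$ be the set of cells in the first $G$ rows or the first $G$ columns.

\begin{lem}\label{lem:network}
Fix $G$ and $K$, and let $a$ be large. Let $w_1,\ldots,w_n$ be rank one matrices whose restrictions to $\Omega$ are independent. Let $\phi:A\otimes B\to\CC^t$ be a surjection that kills the $w_i$ and all cells outside $\Omega$, where $t+n\le Kb$. Then $\ker\phi$ is a limit of spaces spanned by $w_1,\ldots,w_n$ and further rank one matrices.
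\end{lem}

\begin{proof}
Appending $n$ coordinates supported on $\Omega$ and dual to the $w_i$ reduces us to $n=0$. We assign vectors $v_{ij}\in\CC^t$ to the cells in a certain order, starting with $t$ cells that carry a basis. Each later cell will be tied to earlier cells by a linear relation whose coefficient matrix has rank one. For instance, its vector may be a combination of earlier vectors in its row, or in its column. These relations then span the kernel. The cells of $\Omega$ will get the values of $\phi$, and all other cells will get values that tend to zero with a parameter $\tau$.

In each row $i>G$ mark $G+1$ {\em relay} cells outside $\Omega$, with at most $G+1$ in any column. Each cell $(i,j)$ with $j\le G<i$ gets a relay in its row, which is to carry $\tau v_{ij}$. Each cell $(i,j)$ with $i,j\le G$ gets a spare relay $(i',j')$, which is to carry $-\tau^2v_{ij}-\tau v_{ij'}-\tau v_{i'j}$. Both prescriptions are rank one relations. So it remains to produce given vectors in at most $3G$ cells of each column $j>G$.

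Write $\CC^t$ as a sum of boundedly many spaces $H_l$ of dimension at most $b/3$. For each $l$ reserve one master row and $10G$ source rows, all below row $G$. In these rows we use only cells that are neither relays nor in $\Omega$. Fill the master row with $\tau$ times general vectors of $H_l$, beginning with a basis. Each source row copies $\dim H_l$ of them along columns. Half of the source rows use the left half of the matrix for this, and the others use the right half. In every column $j>G$ at least $3G$ source cells remain unused, and each of them can carry any vector of $H_l$. We let them carry $\tau$ times the $H_l$-components of the vectors wanted in that column. The wanted vectors are then combinations within the column. All remaining cells get zero.
\end{proof}

\begin{thm}\label{thm:near}
For each $\mu_0$ there is an $a_0$ such that $\Phi$ has maximal rank whenever $a\ge a_0$ and $t\le\mu_0m$.
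\end{thm}

\begin{proof}
We first construct a map $\phi$ to which Lemma \ref{lem:network} applies. If $t>3m/2$, we take $w_i=e_i\otimes e_i$ for $i\le G$, with $G$ large in terms of $\mu_0$, and we let $\phi$ be general on the other cells of $\Omega$.

If $t\le3m/2$, put $G=180$ and $n=\lceil7t/\rho\rceil$, or $n=1$ when $\rho=0$. Take general $w_1,\ldots,w_n$ and general $\rho$-dimensional subspaces $U_1,\ldots,U_n$ of $(\CC^t)^*$. Consider the maps $\phi$ supported on $\Omega$ that satisfy the linear conditions $\phi(w_i)=0$ and $\phi(T_i)\subseteq U_i^\perp$. We claim that the general solution has $\phi(T_i)=U_i^\perp$ for all $i$. By symmetry it suffices to show this for $i=1$.

Divide the indices into at most $90$ groups, each of size at most $\max(1,m/4\rho)$, the first group being $\{1\}$. Let $V_g$ be the direct sum of the $U_i$ in group $g$. These spaces have dimension at most $m/2$ and meet pairwise in zero. For group $g$, let $B_g\subset B$ be spanned by $e_g,e_{G+1},e_{G+2},\ldots$, with one vector for each member. Let the $y_i$ of that group be a basis of $B_g$. Let its $x_i$ approach $e_g$ along the line towards $e_{g+90}$, and then let its $y_i$ approach $e_g$ within $B_g$. The span $Q_g$ of its $w_i$ tends to $e_g\otimes B_g$, and each $Q_g+T_i$ tends to
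$$e_g\otimes B\ +\ e_{g+90}\otimes B_g\ +\ A\otimes e_g .$$
These spaces are supported on $\Omega$, and those of $g$ and $g'$ share only the cells $(g,g')$ and $(g',g)$. Since $V_g\cap V_{g'}=0$, the linear conditions remain independent in the limit. So every limit solution is a limit of solutions. One limit solution sends the $m$ cells of the limit of $T_1$ to a basis of $U_1^\perp$, with $(1,g)$ and $(g,1)$ going into $V_g^\perp$, and it kills all other cells. This proves the claim.

In both ranges $\phi$ is surjective, and it is injective on $T_1$. By Lemma \ref{lem:network}, a general configuration therefore has $\dim N_i=\rho$. Suppose that maximal rank fails. Take $\Lambda$ as in Lemma \ref{lem:basic}(b), and put $j=t-\lambda$ and $\nu'=m-\varrho$. Since $h^0>\lambda\eps/t$, inequality (\ref{eq:count}) gives
$$\dim\cL\ >\ s(\varrho-\lambda m/t)\ =\ s(\lambda\rho/t-\nu)\ =\ s(jm/t-\nu').$$
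We have $\dim\cL\le\lambda j$. We also have $\dim\cL\le\lambda\rho$, because $\Lambda$ has a basis of vectors taken from the $N_i$. As $s/t\to\infty$ with $a$, it follows that
\begin{equation}\label{eq:nu}
\nu>\lambda\rho/2t\qquad\hbox{and}\qquad\nu'>jm/2t .
\end{equation}
The existence of a $\lambda$-dimensional space $\Lambda$ of rank at most $\varrho$ on given spaces $T_i$ is a closed condition. So such a space exists for our map $\phi$ as well.

For $t\le3m/2$ the $n$ spaces $\phi(T_i)$ are general. By Kleiman's transversality theorem $n\nu\nu'\le\lambda j$, and (\ref{eq:nu}) gives $n<6t/\rho$. This is a contradiction.

For $t>3m/2$ put $n=\lceil24\mu_0\rceil$. Remove from $T_1,\ldots,T_n$ the cells that two of them share. What remains is mapped to $n$ general subspaces of dimension $m-2n+2$. If $\nu'\ge4n$, then as before $n\nu\nu'/2\le\lambda j$, so $n<8t^2/\rho m\le24\mu_0$. Hence $\nu'<4n$, and $j<8n\mu_0$ by (\ref{eq:nu}). Each of $T_1,\ldots,T_G$ contains a nonzero vector that $\phi$ sends into the $j$-dimensional space $\Lambda^\perp$. A cell lies in at most two of the $T_i$, so at least $G/2$ of these vectors are independent. Each such vector depends on $m$ parameters and imposes $t-j$ conditions on $\phi$. Thus $(\rho-j)G/2\le jt$, which gives $G\le8j$. This is false for large $G$.
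\end{proof}

\section{Collisions}

The remaining formats are covered by the following result.

\begin{thm}\label{thm:far}
There is a constant $\mu_0$ such that $\Phi$ has maximal rank whenever $t\ge\mu_0m$.
\end{thm}

We will let the $x_i$ collide at basis vectors $e_v$ of $A$. The problem then splits into one problem for each {\em layer} $e_v\otimes B\otimes C$. We begin with a tool for a single layer.

A {\em pattern} is a finite set $P$ of pairs $(i,j)$, which we now call cells. Let $\kappa_P(e)$ be the codimension of the variety given by $y_i\cdot z_j=0$ for $(i,j)\in P$, where $y_i,z_j\in\CC^e$. It is monotone in $P$, and it is additive for patterns with disjoint rows and columns. We call $P$ {\em good} for $p\times q$ if
$$\kappa_P(e)\ \ge\ |P|\,\bigl(1-(1-e/p)(1-e/q)\bigr)\qquad\hbox{for }1\le e\le\min(p,q).$$

\begin{lem}\label{lem:pattern}
{\rm (a)} If $P$ is good and $|P|\ge pq$, then the matrices $y_i\otimes z_j$, $(i,j)\in P$, span $\CC^p\otimes\CC^q$ for general $y_i\in\CC^p$ and $z_j\in\CC^q$.

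{\rm (b)} If the $j$-th column of $P$ has at most $e-j+1$ cells for each $j$, then $\kappa_P(e)=|P|$.

{\rm (c)} If $P$ has $w$ columns, of sizes $\ell_j$, then $\kappa_P(e)\ge\sum_j\min(e,(\ell_j-w)_+)$. The same holds for rows.

{\rm (d)} If $P$ has at most $w$ rows and $w$ columns, and $8w\le\min(p,q)$, then $P$ is good.
\end{lem}

\begin{proof}
A bilinear form of rank $e$ kills all $y_i\otimes z_j$ on a locus of codimension $\kappa_P(e)$. In (a) this is at least $e(p+q-e)$, which exceeds the dimension of the projective variety of such forms.

For (b) and (c), stratify by the set of $j$ for which $z_j\notin\langle z_1,\ldots,z_{j-1}\rangle$. The cells in these columns impose independent conditions on the $y_i$. Every other $z_j$ satisfies $e-r_j$ conditions, where $r_j<j$ counts the earlier columns of the first kind. This gives (b). For (c), discard the columns with $\ell_j\le w$, and note that $\sum r_j$ is at most $w$ times the number of columns of the first kind.

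For (d), cut the rows and the columns into $n\le\max(1,4w/e)$ classes of size at most $\lceil e/2\rceil$. One of the $n$ cyclic block diagonals contains at least $|P|/n$ cells, and (b) applies to each of its blocks. So $\kappa_P(e)\ge|P|\min(1,e/4w)$.
\end{proof}

We allow two kinds of points. A {\em tangent member} contributes its whole tangent space. A {\em fibre} contributes only $x_i\otimes y_i\otimes C$. A {\em cluster} at $e_v$ consists of $R$ members, of which $r$ are tangent. Its cells are the pairs $(i,j)$ of members with $j$ tangent. Place the members at the leaves of a rooted tree, and label each inner node by a layer other than $v$.

\begin{lem}\label{lem:tree}
The span of a cluster has a limit that contains the following. Layer $v$ gets all $y_i\otimes C$, and $B\otimes z_j$ for all tangent $j$. Every other layer gets the $r$ diagonal cells $y_j\otimes z_j$. Each other cell $y_i\otimes z_j$ goes to the layer that labels the node separating $i$ from $j$.

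Suppose moreover that the children of a node are three tangent members. Then one of its six dimensions can be sent to any further layer other than $v$. The cells of this triple in each layer are then replaced by a subspace of its $3\times3$ block, of the corresponding dimension.
\end{lem}

\begin{proof}
Put $x_i=e_v+\sum_d\tau^d\theta_{id}e_{v(i,d)}$. Here $v(i,d)$ labels the $d$-th node on the path to $i$, and the scalars $\theta_{id}$ distinguish the children of that node. The span contains $(x_i-x_j)\otimes y_i\otimes z_j$. Letting $\tau\to0$ gives the first claim.

For a triple, use three general vectors $p_i$ in a coordinate plane $\Pi=\langle e_{v'},e_{v''}\rangle$ as the last terms of the $x_i$. The limit contains all $A\otimes y_i\otimes z_i$ and $(p_i-p_j)\otimes y_i\otimes z_j$. The rest of the limit depends only on the spans of the three $y_i$ and of the three $z_i$. Identify both spans with $\CC e_0\oplus\Pi$, put $y_i=z_i=e_0+\tau p_i$, and let $\tau\to0$ again. The $y_i\otimes z_i$ give every layer the three-dimensional symmetric product $e_0\cdot(\CC e_0\oplus\Pi)$. For the three differences $p=p_i-p_j$ we also obtain $p\otimes(e_0\wedge p)$ and $p\otimes p^2$. These six vectors are independent, and their projections to layer $v'$ span a space of dimension $2+3$. Scaling $e_{v''}\in A$ to zero leaves five dimensions in layer $v'$ and one in layer $v''$.
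\end{proof}

We call this movable dimension a {\em unit}. When we test whether a given layer is filled, we may rescale the bases of each triple so that its subspace degenerates to one spanned by cells. Thus each layer receives a pattern from each cluster.

\begin{proof}[Proof of Theorem \ref{thm:far}]
Fix a small constant $\eta>0$. Note that $a\ge\mu_0$. The symbol $o(\cdot)$ refers to $\mu_0\to\infty$. We distinguish {\em Case A}, where $c\le(1+\eta)m$, from {\em Case B}, where $c>(1+\eta)m$. Implied constants are absolute in Case A and may depend on $\eta$ in Case B.

{\em Step 1: reduction.} We prove maximal rank for $T_1\oplus\cdots\oplus T_{s'}\to W\otimes\CC^{c'}$. This is the problem of $s'$ tangent members and $s-s'$ fibres in format $a\times b\times c'$. In Case A we take $(c',s')=(c,s)$. In Case B we take any $c'$ between $\eta m/2$ and $(1+\eta/2)m$, and we let $s'$ be either rounding of $c't/m$. Maximal rank then holds for this $c'$ and all $s'\le s$. This suffices, for we can split $C$ into summands of dimension $m$ and one summand of dimension $c'$. Each summand of dimension $m$ is exactly filled by $t$ of the points. We fill these summands in turn, as long as points remain, and give any remaining points to the last one.

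Put $\mu=s'/c'$, so that $\mu_0-1\le\mu\le a/2+1$. If $s'm<c't$, we add $c't-s'm=O(b)$ general rank one matrices to the last layer. It then suffices to fill all layers.

{\em Step 2: senders and receivers.} We place clusters in an odd number $n$ of layers, the {\em senders}. The other layers, including the last, are {\em receivers}. Sender $v$ gets $R_v=R+O(1)$ members, of which $r_v=r+O(1)$ are tangent, where $r=s'/n$. After its own cluster is factored out, this layer is a space of $(b-R_v)\times(c'-r_v)$ matrices. It gets $s'-r_v$ diagonal cells, so the number of further cells it needs is
$$d_v=(b-R_v)(c'-r_v)-(s'-r_v).$$

In Case A, define $R^*<b$ by $(b-R^*)(c-R^*)=s+\eta^2b^2$. Then $b-R^*\ge\eta b/7$. Indeed, $c-b\le3\eta b$ if $a\le\eta b$, and $s/c\ge\eta b/7$ otherwise. Since $bc-s\sim(b+c)s/a$, $c\le2.1b$ and $s/a\ge b/3-1$, the same equation gives $R^*\ge1.1s/a$. Let $n$ be an odd integer nearest to $s/R^*$. Then $R=r=R^*+o(b)$ and $d_v=\eta^2b^2+o(b^2)$.

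In Case B, for any $n\ge s/b-2$ we have $r\le(1+o(1))bc'/c$, and hence
\begin{equation}\label{eq:margin}
r\ \le\ (1-\eta/4)\min(b,c').
\end{equation}
Let $R_v$ be the largest integer with $(b-R_v)(c'-r_v)\ge s'$. Then $0\le d_v<3b$ and $b-R_v\ge\mu$. We have $\sum R_v=\psi(n)+O(a)$, where $\psi(n)=nb-\mu n^2/(n-\mu)$ has derivative $O(b)$ in this range. From $\mu\le ab/2m$ and $a\le b$ we get $a^2/(a-\mu)\le0.7m$, so $\psi(a)\ge s+t/4$. Take the largest odd $n\le a$ with $\sum R_v\le s$. Then $a-n\to\infty$, and $O(b)$ fibres are left over. We spread these evenly over the receivers. Since $R\sim s/n$ and $s'\le(1-\eta/4)s$, we have $R_v\ge r_v$ and $R\ge b/3$.

In both cases $n\ge a/4$ and $r\to\infty$. Each receiver is a space of $p\times c'$ matrices with $p=b-o(b)$.

{\em Step 3: the trees.} Let $k$ be a power of two. In Case A we take it within a factor two of $\eta^{-3/2}$, and we put $g=\lceil(r+1)/k\rceil$. In Case B we take $k$ very large in terms of $\eta$, and we put $g=\lceil\eta^{-3}\rceil$.

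Order the members of a cluster. The first $\max(r_v,\lfloor\eta^2b\rfloor)$ form the {\em core}, which contains all tangent members. Cut the core into $k$ consecutive {\em blocks} and the other members into $k$ {\em outer parts}, sharing both kinds of members evenly. The {\em line} of a member consists of the cells that join it to earlier members. It has at most $2b$ cells. {\em Piece} $l$ is the union of the lines of block $l$ and outer part $l$.

Starting from the root of the tree, split off one member at a time from the end, until $k/2$ blocks remain. Each of these lines can be sent to any layer. Then split off one block at a time. A block with $l\le k/4$ branches into as many triples of tangent members as possible, and single members. A block with $k/4<l\le k/2$ branches into {\em groups}. Each group has between $g/2$ and $g$ tangent members, followed by an even share of the fibres of the block. Within a group we again split off one member at a time from the end. If such a step separates at least $g/2$ cells, we call this set of cells a {\em token}. It has at most $2g$ cells.

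Each cluster has at least $r/13$ units and at least $\max(r,\eta^2b)/10$ tokens. Those that we do not use stay with the other cells in the lines of their block. Together they form a {\em lump}, which goes to a single layer.

{\em Step 4: filling the senders.} Give sender $v$ tokens as long as their total size is at most $d_v$, and make up the rest with fewer than $2g$ units. For each receiver, also reserve $2g$ units and tokens of total size between $2b$ and $3b$. This uses only a small fraction of the supply. Indeed, the tokens of one cluster have total size at least $\eta^{3/2}b^2/400$ in Case A and at least $b/20\eta$ in Case B. We divide the senders into two halves and let each half draw on the clusters of the other, taking tokens from the groups in rotation. In Case B a sender needs at most $6b/g$ tokens, while at least $s'/10g$ groups are available. So it gets at most one token from each group.

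In both cases, every connected component of the pattern in a sender has at most $g+1$ rows and columns. This is less than $\min(b-R_v,c'-r_v)/8$. By Lemma \ref{lem:pattern}(a) and (d), every sender is filled.

{\em Step 5: dealing to the receivers.} List the $kn$ pieces as follows. Position $j$ holds a piece of cluster $j\bmod n$, and its index minus one is $j\bmod k$ with the binary digits reversed. Each piece occurs once because $n$ is odd. An interval of the list is a union of full periods modulo $k$ and of $O(\log k)$ dyadic intervals. So among any $M$ consecutive pieces, the number with index at most $l$ is
\begin{equation}\label{eq:disc}
Ml/k+O(\log k).
\end{equation}

Treat the receivers in turn. Each has its diagonal cells and takes the unused reserve of its predecessor. It then takes lumps and lines in the order of the list, as long as its total stays at most $pc'$. Once a lump does not fit, it continues with lines only. Indices above and below $k/2$ alternate, so this stops within a bounded number of pieces, with fewer than $2b$ cells missing. The reserve brings the total to exactly $pc'$. The last receiver takes all that remains. A cluster supplies $R_vc'+r_vm$ dimensions in all, so the last total exceeds $pc'$ by $(s'm-c't)_+=O(b)$.

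Each receiver thus gets $M$ consecutive pieces, of which only boundedly many are incomplete. A piece has at most $(2+o(1))Rr/k$ cells, and $s'\le(1/2+o(1))bc'$. Hence $M\ge k/5$. Any $n$ consecutive pieces have at least $s'R/2k>bc'$ cells. Hence $M\le n$, and the $M$ pieces come from distinct clusters.

{\em Step 6: the receivers are filled.} The components that come from the other clusters lie within single blocks, so they are good by Lemma \ref{lem:pattern}(d). If $r\le2\eta^2b$, the pattern from any one cluster has at most $3\eta^2b$ rows and columns, and the same lemma applies. So assume $r>2\eta^2b$. The cores now consist of tangent members.

Let $P$ be the union of the patterns from the $M$ clusters, and put $\xi=(\log k)/k$. By (\ref{eq:disc}) we have $|P|=(1+O(\xi))MRr/k$. Let $\omega=5b/k$, and consider the pattern $P_l$ of a cluster that contributes piece $l$. Outside the diagonal blocks, it consists of three rectangles, or of parts of them if the piece is incomplete. Two of them join block $l$ to the earlier blocks, and the third joins outer part $l$ to all tangent members.

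Suppose that the piece is complete. Apply Lemma \ref{lem:pattern}(c) to the columns of block $l$, restricted to earlier rows. Apply it also to the rows of block $l$ and outer part $l$, restricted to the other columns. Up to a factor $1+o(1)$ from rounding, this gives
$$\kappa_{P_l}(e)\ \ge\ \frac{2r}{k}\min\Bigl(e,\bigl(\tfrac{lr}{k}-\omega\bigr)_+\Bigr)+\frac{R-r}{k}\min(e,r-\omega).$$
For any piece and $e\ge r/2$, delete those cells outside the diagonal blocks whose earlier member has position above $e-\omega$. Lemma \ref{lem:pattern}(b) applies to each component of what remains, if we list the columns of block $l$ first. With the same rounding, this gives
$$|P_l|-\kappa_{P_l}(e)\ \le\ \frac{2r}{k}\bigl(\tfrac{lr}{k}+\omega-e\bigr)_++\frac{R-r}{k}(r+\omega-e)_+ .$$
Both right sides are monotone in $l$. Summing with (\ref{eq:disc}), we find
$$\begin{array}{rcll}
\kappa_P(e)/|P|&\ge&(1-O(\xi))\bigl(1-(1-e/R)(1-e/r)\bigr)&\hbox{ for }e\le r/2,\\[3pt]
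1-\kappa_P(e)/|P|&\le&(1+O(\xi)-e/R)\,(1+O(\xi)-e/r)_+&\hbox{ for }e\ge r/2 .
\end{array}$$
Hence $\kappa_P(e)/|P|\ge1-(1-e/R')(1-e/r')_+$ for all $e$, where $R'=(1+O(\xi))R$ and $r'=(1+O(\xi))r$. We now have
$$r'\le\min(p,c')\qquad\hbox{and}\qquad 1/R'+1/r'\ \ge\ 1/p+1/c' .$$
In Case A this holds because $R=r\le(1-\eta/8)b$ and $\xi/\eta$ is small. In Case B it follows from (\ref{eq:margin}), $R\le b$ and the choice of $k$. These inequalities imply $(1-e/R')(1-e/r')\le(1-e/p)(1-e/c')$ for $0\le e\le r'$, since the difference divided by $e$ is linear and has the right sign at both ends. So $P$ is good, and Lemma \ref{lem:pattern}(a) shows that the receiver is filled.
\end{proof}

\section{Generic rank and identifiability}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $\mu_0$ from Theorem \ref{thm:far} and then $a_0$ from Theorem \ref{thm:near}. These two results cover all formats with $a\ge a_0$. Theorem \ref{thm:short} and Example \ref{ex:strassen} cover each of the finitely many smaller values of $a$ once $b$ is large.
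\end{proof}

\begin{cor}
Let $a\times b\times c$ be a format as in Theorem \ref{thm:main}.

{\rm (a)} The generic rank is $\lceil abc/(a+b+c-2)\rceil$, except that it is one larger when $a=3$ and $b=c$ is odd.

{\rm (b)} If $s<\lfloor abc/(a+b+c-2)\rfloor$, then a general tensor of rank $s$ has a unique decomposition into $s$ tensors of rank one.

{\rm (c)} Outside the exceptional case, the naive Bayes model with $s$ hidden classes for three variables with $a$, $b$ and $c$ states has dimension $\min\{s(a+b+c-2),abc\}-1$.
\end{cor}

\begin{proof}
Part (a) is immediate from Theorem \ref{thm:main} and \cite{Str}. For (b) we use \cite[Theorem 1.5]{MM}. It states that an irreducible non-degenerate variety with non-degenerate Gauss map is $s$-identifiable if its affine tangent spaces at $s+1$ general points are independent. The Segre variety is smooth and not linear, so its Gauss map is non-degenerate. Part (c) holds because the nonnegative parameters are Zariski dense, and probabilities sum to one.
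\end{proof}

In the range of (b), the parameters of the naive Bayes model are therefore generically identifiable up to relabeling the hidden classes.

\end{document}
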